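\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\newcommand{\sO}{\mathscr{O}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\om}{\omega}\newcommand{\ts}{\otimes}
\newcommand{\Se}{\mathsf{S}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\bHom}{\overline{\mathcal{H}om}}
\DeclareMathOperator{\Db}{D^b}
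\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Homological projective duality in the magic square]{Homological projective duality for the third row of Freudenthal's magic square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homological projective duals of the Grassmannian $\Gr(3,6)$, the spinor fifteenfold and the Freudenthal variety $E_7/P_7$. In each case the dual is a noncommutative resolution of the double cover of the dual projective space branched along the invariant quartic. For $\Gr(3,6)$ this was conjectured by Deliu. For $E_7/P_7$ we first construct a full Lefschetz collection, using the Cayley plane of lines through a point.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The third row of the magic square}
Let $X\subset\PP(V)$ be one of the following complex varieties, homogeneous under the group $G$.
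\[
\begin{array}{c|ccc}
a & 2 & 4 & 8\\ \hline
X & \Gr(3,6) & \mathbb S_{12}=\mathrm{OG}_+(6,12) & E_7/P_7\\
G & \mathrm{SL}_6 & \mathrm{Spin}_{12} & E_7\\
\dim V & 20 & 32 & 56
\end{array}
\]
Its dimension is $d=3a+3$, and $\om_X\cong\sO_X(-r)$ with $r=2a+2$. We recall some facts from \cite{LM}. The space $V$ is symplectic and $X$ is Legendrian. The lines through a point of $X$ are parametrized by a Severi variety, which is the Cayley plane when $a=8$. The group $G$ has four orbits in $\PP=\PP(V^*)$. The complement of the open one is the dual variety $X^\vee$, an irreducible quartic. The two smallest orbits form its singular locus, of codimension $a+3$ in $\PP$. We denote by $Y\to\PP$ the double cover branched along $X^\vee$.

\subsection*{Homological projective duality}
Let $\cH\subset X\times\PP$ be the universal hyperplane section. To a Lefschetz decomposition $\Db(X)=\langle\cA_0,\cA_1(1),\ldots,\cA_{r-1}(r-1)\rangle$, Kuznetsov \cite{Kuz07} attaches the category
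\[
\cC=\langle \cA_1(1)\boxtimes\Db(\PP),\ldots,\cA_{r-1}(r-1)\boxtimes\Db(\PP)\rangle^\perp\subset\Db(\cH).
\]
A variety over $\PP$, possibly with a sheaf of algebras, is \emph{homologically projectively dual} to $X$ if its derived category is $\PP$-linearly equivalent to $\cC$. It then describes the derived categories of all linear sections of $X$. This is a main motivation for constructing Lefschetz collections on homogeneous spaces, such as that of Faenzi and Manivel on the Cayley plane \cite{FM}.

Few duals have been identified. They include those of $\mathrm{LG}(3,6)$ and of the spinor tenfold \cite{Kuz06}, and those of certain determinantal and Pfaffian varieties \cite{BBF,RS}; see \cite{Kuz14} for a survey. Deliu \cite{Del} conjectured that the dual of $\Gr(3,6)$ is a noncommutative resolution of $Y$. Linear sections of $\mathbb S_{12}$ were compared with quartic double fivefolds in \cite{IM,Abu}. Benedetti, Faenzi and Smirnov \cite{BFS} found a full Lefschetz collection on $\mathbb S_{12}$. On $E_7/P_7$ they obtained a numerically exceptional one and conjectured that it is exceptional and full. Full exceptional collections exist on every $G/P$ by \cite{SvdK}, but that construction gives no Lefschetz structure.

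\subsection*{The main result}

\begin{thm*}
Let $X$ be $\Gr(3,6)$, $\mathbb S_{12}$ or $E_7/P_7$.
\begin{enumerate}
\item There is a Lefschetz decomposition
\[
\Db(X)=\langle\cA,\cA(1),\cB(2),\ldots,\cB(r-1)\rangle,
\]
where $\cB$ is generated by three exceptional vector bundles, and $\cA$ by $\cB$ and one more exceptional object.
\item There is a maximal Cohen--Macaulay sheaf $M$ on $Y$ such that the sheaf of algebras $\Lambda=\mathcal End_Y(\sO_Y\oplus M)$ has finite homological dimension and $(Y,\Lambda)$ is homologically projectively dual to $X$.
\end{enumerate}
\end{thm*}

Part (1) was known for $a=2,4$. As $M$ is locally free on the smooth locus of $Y$, the pair $(Y,\Lambda)$ is a noncommutative resolution of $Y$. We do not compute $M$ explicitly, and for $a=8$ we do not show that the fourth generator of $\cA$ is a bundle.

\begin{cor*}
Let $W\subset V^*$ be a general subspace of dimension $\ell$, with $2\le\ell\le a+3$. Let $X_W=X\cap\PP(W^\perp)$, let $Y_W$ be the part of $Y$ over $\PP(W)$, and let $\mathcal K(Y_W)={}^\perp\langle\sO(2-\ell),\ldots,\sO(-1)\rangle$ be its Kuznetsov component. Then
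\[
\Db(X_W)=\langle\mathcal K(Y_W),\cB(1),\ldots,\cB(r-\ell)\rangle.
\]
\end{cor*}

A general quartic in $\PP^5$ is a section of the $\mathrm{Spin}_{12}$ quartic \cite{Abu}. So the three-dimensional Calabi--Yau category of a general quartic double fivefold is a component of a linear section of $\mathbb S_{12}$.

The proof has two parts. In Sections \ref{s1} and \ref{s2} we show that $\cB$ can be made of two blocks of mutually orthogonal bundles, with a residual category generated by two orthogonal objects. The work here is for $E_7/P_7$. Our bundles are analogues of those of \cite{FM}. For fullness we adapt the use of Steinberg weights \cite{Ste} and Demazure functors in \cite{SvdK}, moving the centre from which weights are measured. The vanishing for small weights is in the spirit of \cite{KPo}.

In Section \ref{s3} we show that the two residual objects produce the double cover, and that having only two blocks bounds the degrees of morphisms in $\cC$. The rotation functor used there comes from \cite{Kuz19,KPe}, and the counting of degrees along a helix from \cite{BP}. In Section \ref{s4} we deduce that $\cC$ has a tilting object. No geometric resolution of $Y$ is needed.

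\section{Three bundles on the Freudenthal variety}\label{s1}

Until Proposition \ref{blocks}, $X=E_7/P_7$. We number the roots as in Bourbaki and give them square length $2$. Let $L$ be the Levi subgroup and $\rho_L=\rho-9\om_7$ the half-sum of its positive roots. Then $|\rho|^2=399/2$ and $|\rho_L|^2=78$. An $L$-dominant weight $\lambda$ gives an irreducible bundle $\cE_\lambda$, with $\cE_{\om_7}=\sO(1)$ and $\cE_{\om_1}=T_X$.

Write $\lambda=\nu+s\om_7$, where $\nu\perp\om_7$ is a dominant weight of $E_6$, and put $[\nu]_s=\cE_\lambda$. The fundamental weights of $E_6$ are denoted $\nu_1,\ldots,\nu_6$. All branching rules and tensor products below can be found in \cite{Sla}. Three trivial bundles have the following irreducible factors:
\begin{align*}
V:&\quad [0]_{\pm1},\ [\nu_6]_{1/3},\ [\nu_1]_{-1/3};\\
\mathfrak e_7:&\quad [\nu_1]_{2/3},\ [\nu_2]_0,\ [0]_0,\ [\nu_6]_{-2/3};\\
V_{\om_2}:&\quad [\nu_2]_{\pm1},\ [\nu_3]_{1/3},\ [\nu_6]_{1/3},\ [\nu_5]_{-1/3},\ [\nu_1]_{-1/3}.
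\end{align*}

Let $x^+$ be the dominant Weyl conjugate of a real weight $x$, and let $\le$ be the dominance order. If $\cE_\gamma$ is a summand of $\cE_\lambda\ts\cE_\mu$, then $\gamma+\rho_L$ lies in the convex hull of the Weyl orbit of $\lambda+\mu+\rho_L$. By Bott's theorem, $\cE_\gamma(-9)$ is acyclic unless $\gamma+\rho_L$ is regular. Hence, whenever $x+y=\lambda+\mu+\rho_L$,
\begin{equation}\label{bott}
H^\bullet(\cE_\lambda\ts\cE_\mu(-9))\ne0\quad\Longrightarrow\quad \rho\le x^++y^+.
\end{equation}
Set
\[
N(\lambda)=|\lambda+\rho_L/2|^2-|\rho_L/2|^2=(\nu,\nu+\rho_L)+\tfrac32s^2.
\]
This number does not change when $\cE_\lambda$ is dualized. From \eqref{bott} and the triangle inequality we get
\begin{equation}\label{small}
\RHom(\cE_\mu(9),\cE_\lambda)=0\qquad\text{if } N(\lambda),N(\mu)<243/8.
\end{equation}

The lines through $x\in X$ sweep out a cone $C_x$ over the Cayley plane. Let $\cF_k$ be the homogeneous bundle with fibre $H^0(C_x,\sO(k))$. Since $C_x$ is projectively normal, $\cF_k$ is a quotient of $H^0(X,\sO(k))\ts\sO$. The order of vanishing at $x$ filters it with factors
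\[
\cE_{j\om_6}(k-2j)=[j\nu_6]_{k-2j/3},\qquad 0\le j\le k.
\]
Thus $\cF_0=\sO$, and $\cF_1^*$ is the bundle of affine tangent spaces. As $X$ is Legendrian, we have
\begin{equation}\label{leg}
0\to\cF_1^*\to V\ts\sO\to\cF_1\to0.
\end{equation}

\begin{lem}\label{exc}
For $k=0,1,2$, give $\cF_k(p)$ the index $2p+k$. These bundles are exceptional. If $E,E'$ are two distinct ones and $0\le\mathrm{ind}\,E-\mathrm{ind}\,E'\le35$, then $\RHom(E,E')=0$.
\end{lem}

\begin{proof}
We compute $H^\bullet(\cF_l^*\ts\cF_k(-p))$. By Serre duality we may assume $0\le2p+l-k\le18$. Then $p'=p+l-k$ satisfies $-1\le p'\le10$.

The factors of $\cF_l^*$ are the $\cE_{i\om_1}(-l)$ with $i\le l$. For $i,j\le2$,
\[
\cE_{i\om_1}\ts\cE_{j\om_6}=\bigoplus_{0\le y\le n\le\min(i,j)}\cE_{(i-n)\om_1+y\om_2+(j-n)\om_6}(2n-y).
\]
So our bundle has factors $\cE_\lambda$ with
\[
\lambda=x\om_1+y\om_2+z\om_6-m\om_7,\qquad x=i-n,\quad z=j-n,\quad m=p'+2z+y.
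\]
Pair $\lambda+\rho$ with the $27$ positive roots involving $\alpha_7$, and write the results as $h-m$. The root $\alpha_7$ gives $h=1$, and the others give $h\ge2+z$. Among the values of $h$ are $6+x+z$ and the integers in
\[
[2,5]+z,\quad [5,8]+y+z,\quad [7,11]+x+y+z,\quad [10,13]+x+y+2z.
\]
Since $x,y,z\le2$, and $y=2$ forces $x=z=0$, they cover $[2+z,\,13+x+y+2z]$. Hence $\cE_\lambda$ is acyclic unless $m\le0$, when it has only $H^0$, or $2\le m\le z+1$, when it has only $H^1$. Both cases require $p'\le0$.

If $p'=-1$, the bundle is $\cF_2(-1)$. One factor has $H^0=V$ and one has $H^1=V$. If $p'=0$, then $p=k-l\ge0$. The factors with $y=z=0$ have $H^0=V_{x\om_1}$, and those with $y=0$, $z=1$ have $H^1=V_{x\om_1}$. The first are indexed by $0\le n\le i\le l$, the second by the same pairs subject to $n<k$. So the Euler characteristic is $0$ if $l<k$ and $1$ if $l=k$. It remains to prove that $\Hom(\cF_l(p),\cF_k)=0$ for $p\ge1$ and that $\Hom(\cF_k,\cF_k)=\CC$.

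The relation $y\in C_x$ between points of $X$ is symmetric. Thus, for a homogeneous bundle $E$, we have $\Hom(E,\cF_k)=H^0(X,E'(k))$, where $E'$ has fibre $H^0(C_y,E^*)$ at $y$. This fibre is zero for $E=\cF_l(p)$ with $p\ge1$, since $\cF_l$ is globally generated.

For $E=\cF_k$ with $k\ge1$, it consists of the linear forms on $H^0(X,\sO(k))$ that kill the ideal of $C_x$ for all $x\in C_y$. This is a module over the stabilizer of $y$, and it contains evaluation at $y$. Any larger submodule contains the first derivatives at $y$. Choose $x\in C_y$ whose tangent space differs from that of $y$, and a linear form $f$ vanishing on $C_x$ but not on $C_y$. If $g$ is linear and $g(y)\ne0$, then $fg^{k-1}$ has a nonzero derivative at $y$. So $E'=\sO(-k)$, as required.
\end{proof}

It follows that any $54$ consecutive terms of $\ldots,\sO(k),\cF_1(k),\cF_2(k),\ldots$ form an exceptional collection. Let $\cP$ be the left mutation of $\cF_2(1)$ through $\langle\sO(1),\cF_1(1)\rangle$. Then the same holds for $\ldots,\sO(k),\cF_1(k),\cP(k),\ldots$. By Serre duality and mutation, the orthogonal complements of all these collections of length $54$ are equivalent. Put
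\[
\sD=\langle\sO(k),\cF_1(k),\cP(k)\rangle_{-4\le k\le4}.
\]
Then $\sD\subset\sD(9)^\perp$, and our aim is to describe $\sD(9)^\perp/\sD$.

\begin{lem}\label{gen}
If $N(\lambda)\le57/2$, then $\cE_\lambda$ lies in $\sD$.
\end{lem}

\begin{proof}
Up to duality, the bundles in question are the following.
\[
\begin{array}{c|cccccccc}
\nu&0&\nu_1&\nu_2&\nu_3&\nu_1+\nu_6&2\nu_1&\nu_1+\nu_2&\nu_4\\ \hline
(\nu,\nu+\rho_L)&0&28/3&13&55/3&20&64/3&73/3&27\\
|s|\le&4&10/3&3&7/3&2&5/3&5/3&1
\end{array}
\]
Let $\sD^+$ be generated by $\sD$ and the $\sO(k),\cF_1(k)$ with $|k|\le8$. We first show that these bundles and their duals lie in $\sD^+$. Each step uses an object or an exact sequence in which all factors but one are known to lie in $\sD^+$.

By \eqref{leg}, $\sD^+$ contains $[0]_s,[\nu_1]_s,[\nu_6]_s$ for $|s|\le7$. The twists of $\mathfrak e_7\ts\sO$ give $[\nu_2]_s$ for $|s|\le6$. For $-3\le j\le5$ it contains $\cF_2(j)$, hence $[2\nu_6]_{j+2/3}$. The Koszul complex
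\[
0\to\wedge^2\cF_1^*\to\wedge^2V\ts\sO\to V\ts\cF_1\to S^2\cF_1\to0,
\]
twisted by $\sO(j)$, then gives $[\nu_3]_{j-2/3}$. The twists of $V_{\om_2}\ts\sO$ give $[\nu_5]_{j+2/3}$ for $-5\le j\le3$. The dual Koszul complex gives $[2\nu_1]_{j-2/3}$ in that range.

Next, $V\ts[\nu_6]_{k+1/3}$ gives $[\nu_1+\nu_6]_k$ for $|k|\le3$. The bundle $\mathfrak e_7\ts[\nu_6]_{k+1/3}$ and its dual give $[\nu_2+\nu_6]_{k+1/3}$ and $[\nu_1+\nu_2]_{-k-1/3}$ for $|k|\le2$. Finally $\wedge^2\mathfrak e_7\ts\sO(k)$ gives $[\nu_4]_k$ for $|k|\le1$. The products used here are
\begin{gather*}
\nu_6\ts\nu_6=(2\nu_6)\oplus\nu_5\oplus\nu_1,\qquad \nu_1\ts\nu_6=(\nu_1+\nu_6)\oplus\nu_2\oplus0,\\
\nu_2\ts\nu_6=(\nu_2+\nu_6)\oplus\nu_3\oplus\nu_6,\qquad \wedge^2\nu_2=\nu_4\oplus\nu_2,
\end{gather*}
and their duals.

It remains to remove the extra generators. For $5\le k\le8$, all factors of $\sO(k-9)$ and $\cF_1(k-9)$ have $N\le59/2$. So $\RHom(\sO(k)\oplus\cF_1(k),\cE_\lambda)=0$ by \eqref{small}. For $-8\le k\le-5$, the same bound holds for $\sO(k+9)$ and $\cF_1^*(k+9)$. So $\RHom(\cE_\lambda,\sO(k)\oplus\cF_1(k))=0$ by \eqref{small} and \eqref{leg}. As the generators of $\sD^+$ form an exceptional collection, $\cE_\lambda\in\sD$.
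\end{proof}

\section{The residual category}\label{s2}

We filter $\Db(X)$ by the distance of weights from a fixed point. We start on $G/B$, with its line bundles $L_\lambda$. Call a real weight $c$ \emph{generic} if no two integral weights are equidistant from it. Then $(c,\alpha)\notin\ZZ$ for all roots $\alpha$. So $\lambda-c$ lies in a unique chamber $w_\lambda C$, where $C$ is the dominant one. We say that $\lambda$ is a \emph{Steinberg weight} if $0<(\lambda-c,w_\lambda\alpha_i)<1$ for all $i$. The \emph{weak order} is defined by $w\le w'$ if $\ell(w')=\ell(w)+\ell(w^{-1}w')$.

By Bott's theorem, the equivariant Ext groups from $L_\mu$ to $L_\lambda$ vanish unless $\lambda-\mu=w\rho-\rho$ for some $w$. In particular, any finite set of line bundles can be ordered into an exceptional collection in the equivariant derived category. In that category, let $\nabla^c_\lambda$ and $\Delta^c_\lambda$ be the left and right mutations of $L_\lambda$ through the $L_\mu$ with $|\mu-c|<|\lambda-c|$. In the next lemma $\RHom$ is \emph{not} equivariant.

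\begin{lem}\label{dem}
We have $\RHom(\Delta^c_\mu,\nabla^c_\lambda)=0$ unless $w_\lambda\le w_\mu$ in the weak order. If $\lambda$ is a Steinberg weight, then $\RHom(\Delta^c_\lambda,\nabla^c_\lambda)=\CC$.
\end{lem}

\begin{proof}
We use induction on $\ell(w_\lambda)$, for all $c$ at once. If $w_\lambda=1$, the first claim is empty. For the second, put $x=\lambda-c$ and $\gamma=\rho-w\rho\ne0$. Both $x$ and $\rho-x$ are strictly dominant. Hence $|x+\gamma|>|x|$, and
\[
|x-\gamma|^2=|x|^2+2(\rho-x,\gamma)>|x|^2.
\]
So $\nabla^c_\lambda=\Delta^c_\lambda=L_\lambda$, which is exceptional.

Otherwise, choose a simple root $\alpha$ with $(\lambda-c,\alpha)<0$. Let $\om$ be its fundamental weight and $p$ the associated $\PP^1$-fibration of $G/B$. Write $(c,\alpha)=k+\epsilon$ with $k\in\ZZ$ and $0<\epsilon<1$. Let $\sigma$ be the reflection in the hyperplane $(\cdot,\alpha)=k$, and put $c'=\sigma c$. Consider the functor
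\[
\mathsf D(F)=L_{k\om}\ts p^*p_*(F\ts L_{-k\om})
\]
and its left adjoint $\mathsf D'$.

Use $(\cdot,\alpha)-k$ as a coordinate on each $\alpha$-string, so that $c$ and $c'$ have coordinates $\epsilon$ and $-\epsilon$. Suppose $\mu$ has coordinate $m$. The factors of $\mathsf DL_\mu$ fill the interval $[-m,m]$ of its string if $m\ge0$, and $[m+2,-m-2]$ if $m<0$. Those of $\mathsf D'L_\mu$ fill $[m,-m]$ if $m\le0$, and $[2-m,m-2]$ if $m>0$.

Thus the factors of $\mathsf DL_\mu$ are at distance at most $|\mu-c'|$ from $c$. Equality holds only for $L_{\sigma\mu}$, which occurs exactly when $m\ge0$, once and in degree zero. Likewise the factors of $\mathsf D'L_\mu$ are at distance at most $|\mu-c|$ from $c'$. Equality holds only for $L_{\sigma\mu}$, which occurs exactly when $m\le0$. By adjunction, $\mathsf D$ and $\mathsf D'$ preserve the orthogonality conditions defining $\nabla$ and $\Delta$ respectively. Therefore
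\[
\mathsf D\nabla^{c'}_{\sigma\lambda}=\nabla^c_\lambda,\qquad
\mathsf D'\Delta^c_\mu=\begin{cases}\Delta^{c'}_{\sigma\mu}&\text{if }(\mu-c,\alpha)<0,\\0&\text{otherwise.}\end{cases}
\]
The adjunction also holds without equivariance. So $\RHom(\Delta^c_\mu,\nabla^c_\lambda)$ vanishes unless $s_\alpha w_\mu<w_\mu$, in which case it equals $\RHom(\Delta^{c'}_{\sigma\mu},\nabla^{c'}_{\sigma\lambda})$. Since $\sigma\lambda-c'=s_\alpha(\lambda-c)$, the induction hypothesis applies.
\end{proof}

Now fix a small $t>0$ and a generic $c$ very close to $-\rho_L/2+t\om_7$. Distances will be measured from $c$. Both $-c$ and $\rho_L+c$ are strictly $L$-dominant. Let $\pi:G/B\to X$ be the projection. The first condition shows that $\lambda$ is the farthest weight of $\pi^*\cE_\lambda$. By Bott's theorem, the second shows that $\pi_*L_\mu$ is zero or a shift of some $\cE_{\mu'}$, where $\mu'=\mu$ if $\mu$ is $L$-dominant and $\mu'$ is strictly closer than $\mu$ otherwise.

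Let $W^P$ be the set of $w$ such that $wC$ is $L$-dominant. For $w\in W^P$, let $e_w$ be the Steinberg weight in that chamber. It is $L$-dominant. Put $\nabla_w=\pi_*\nabla^c_{e_w}$. Let $\Delta_w$ be the right mutation of $\cE_{e_w}$, in the equivariant category, through the closer irreducible bundles. By adjunction, $\pi^*\Delta_w=\Delta^c_{e_w}$. So Lemma \ref{dem} computes $\RHom(\Delta_{w'},\nabla_w)$. Both $\nabla_w$ and $\Delta_w$ agree with $\cE_{e_w}$ modulo closer bundles.

List $W^P$ by increasing distance of $e_w$. For an initial segment $S$, let $\cL_S\subset\Db(X)$ be generated by the $\cE_{e_w}$ with $w\in S$.

\begin{lem}\label{filt}
Let $S$ be an initial segment and $w_S$ the next element, if there is one.
\begin{enumerate}
\item The category $\cL_S$ is generated by an exceptional collection of length $|S|$, and $\cL_{W^P}=\Db(X)$.
\item The bundle $\cE_{e_{w_S}}$ is exceptional in $\Db(X)/\cL_S$.
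\item If $w,w'\notin S$ are incomparable in the weak order, there are no morphisms of any degree from $\Delta_{w'}$ to $\nabla_w$ in $\Db(X)/\cL_S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda$ be $L$-dominant and $w=w_\lambda$. Then $\lambda=e_w+w\kappa$ with $\kappa$ dominant. The factors of $V_\kappa\ts\cE_{e_w}$ have highest weights $e_w+\gamma$, with $\gamma$ a weight of $V_\kappa$. So
\begin{equation}\label{reduce}
\text{$V_\kappa\ts\cE_{e_w}$ has $\cE_\lambda$ as a factor once, and its other factors are closer.}
\end{equation}
By induction on the distance, $\cL_S$ contains every $\cE_\lambda$ closer than $e_{w_S}$, and $\cL_{W^P}$ contains all of them.

We now argue by induction on $|S|$, assuming $\cL_S$ admissible. Let $w,w'\notin S$ be equal or incomparable. Let $\cL^1$ be generated by the $\nabla_z$ with $z\in S$ and $z\ge w$. Let $\cL^2$ be generated by the $\Delta_z$ for the remaining $z\in S$. Lemma \ref{dem} gives
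\[
\cL_S=\langle\cL^1,\cL^2\rangle,\qquad \RHom(\cL^2,\nabla_w)=0,\qquad \RHom(\Delta_{w'},\cL^1)=0.
\]
The image of $\nabla_w$ under the right adjoint of $\cL_S\subset\Db(X)$ therefore lies in $\cL^1$, and receives no morphisms from $\Delta_{w'}$. So $\RHom(\Delta_{w'},\nabla_w)$ is unchanged in the quotient. This gives (3). Taking $w=w'=w_S$ gives (2), hence (1) for the next segment.
\end{proof}

To use this we need the sizes of the $e_w$. The map $w\mapsto u=w^{-1}\om_7$ identifies $W^P$ with the weights of $V$. Put $I=\{2,3,5,7\}$, one colour class of the Dynkin diagram, and
\[
\varpi_u=\sum_{i\in I}(u,\alpha_i)\,\om_i.
\]

\begin{lem}\label{weights}
We have $2e_w+\rho_L=w(\rho+\varpi_u)$. The $56$ elements of $W^P$ fall into three groups.
\begin{enumerate}
\item There are $27$ \emph{lower} ones, with $N(e_w)\le57/2$.
\item There are two \emph{middle} ones $w_1,w_2$, with $N(e_w)=61/2$ and $31$. They correspond to $u=\mp\frac12(\alpha_2-\alpha_5+\alpha_7)$.
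\item There are $27$ \emph{upper} ones, with $N(e_w)\ge33$. For these, the weight $f_w=w\rho-\rho_L-e_w$ has $N(f_w)\le57/2$.
\end{enumerate}
\end{lem}

\begin{proof}
We first check that $w^{-1}\rho_L\equiv\rho+\varpi_u$ modulo twice the weight lattice. This is clear for $w=1$. Pass from $w$ to $ws_j$, where $(u,\alpha_j)=1$. If $j\in I$, neither side changes modulo $2$. If $j\notin I$, both change by $\alpha_j$.

So $(\rho_L,w\alpha_i)$ is even exactly when $i\in I$ and $(u,\alpha_i)=\pm1$. The number $(e_w-c,w\alpha_i)\in(0,1)$ is then close to $1-t$ or to $t$, according to the sign. In all other cases it is close to $1/2$. This proves the formula, and gives
\[
4N(e_w)=243/2+2(\rho,\varpi_u)+|\varpi_u|^2.
\]

The roots $\alpha_i$ with $i\in I$ are orthogonal and $|u|^2=3/2$. So $\varpi_u$ has at most three nonzero coefficients, each equal to $\pm1$. The sum of those at $2,5,7$ is odd, because $\frac12(\alpha_2+\alpha_5+\alpha_7)$ is a weight outside the root lattice. Hence $\varpi_u=\pm\theta$ for some $\theta$ in the next table, where $N$ is the value of $N(e_w)$ for $\varpi_u=-\theta$.
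\[
\begin{array}{c|c|c||c|c|c}
\theta&2(\rho,\theta)&N&\theta&2(\rho,\theta)&N\\ \hline
\om_2&49&19&\om_5-\om_3&9&57/2\\
\om_5&75&27/2&\om_3-\om_7&39&43/2\\
\om_7&27&24&\om_2+\om_5+\om_7&151&0\\
\om_2+\om_3&115&6&\om_2+\om_5-\om_7&97&19/2\\
\om_3+\om_5&141&3/2&\om_5+\om_7-\om_2&53&37/2\\
\om_3+\om_7&93&10&\om_2+\om_7-\om_5&1&61/2\\
\om_3-\om_2&17&53/2&&&
\end{array}
\]
For $\varpi_u=+\theta$, the value is $N+(\rho,\theta)$. The last entry equals $\frac12(\alpha_2-\alpha_5+\alpha_7)$ and forces $u=\pm\theta$. The symmetry $u\mapsto-u$ splits the other $54$ weights equally. Finally, $2f_w+\rho_L=w(\rho-\varpi_u)$.
\end{proof}

We can now state the only input of the rest of the paper, for all three varieties. A \emph{block} is a set of exceptional objects that are pairwise orthogonal in both directions.

\begin{prop}\label{blocks}
Let $X$ be $\Gr(3,6)$, $\mathbb S_{12}$ or $E_7/P_7$. There are two blocks $\EE_0,\EE_1$, consisting of three vector bundles in all, with the following property. Put $\EE_{j+2}=\EE_j(1)$. Then any $2r$ consecutive blocks form an exceptional collection, whose orthogonal is generated by a block of two objects.
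\end{prop}

\begin{proof}
On $E_7/P_7$ take $\EE_0=\{\sO,\cF_2(-1)\}$ and $\EE_1=\{\cF_1\}$. By Lemma \ref{exc}, we only have to describe $\sD(9)^\perp/\sD$. Let $\cL_-$ and $\cL_+$ be the categories of Lemma \ref{filt} for the lower elements, and for the lower and middle ones. By Lemma \ref{gen}, $\cL_-\subset\sD$.

We claim that $\sD(9)^\perp\subset\cL_+$. The weight $f_w$ is $L$-dominant. Consider
\[
\phi_w(F)=\RHom(\cE_{f_w}^*(9),F).
\]
Apply \eqref{bott} with $x=\lambda-c$ and $y=w\rho-(e_w-c)$, so that $y^+=\rho-(e_w-c)^+$. We see that $\phi_w(\cE_\lambda)\ne0$ implies $(e_w-c)^+\le(\lambda-c)^+$. So $\phi_w$ kills all bundles closer than $e_w$. For $\lambda=e_w$, only the Cartan component contributes, and $\phi_w(\cE_{e_w})$ is one-dimensional.

Now let $F\notin\cL_+$, and let $w$ be the last element of the smallest segment $S$ with $F\in\cL_S$. Then $w$ is upper, and $\phi_w(F)\ne0$ by Lemma \ref{filt}(2). But $\cE_{f_w}^*\in\sD$ by Lemmas \ref{gen} and \ref{weights}. This proves the claim.

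Next we show that $\cE_{e_{w_1}}$ and $\cE_{e_{w_2}}$ form a block in $\Db(X)/\cL_-$. Their weights $u$ are incomparable in the dominance order, so $w_1$ and $w_2$ are incomparable in the weak order. By the proof of Lemma \ref{filt}, it suffices to see that $\nabla_{w_i}\cong\cE_{e_{w_i}}\cong\Delta_{w_i}$ in this quotient. This is clear for $i=1$.

By Lemma \ref{weights}, $(e_{w_1},\om_7)=1/2$ and $(e_{w_2},\om_7)=1$. So $e_{w_2}$ is in the root lattice and $e_{w_1}$ is not. The centre of $G$ splits the equivariant category, so all factors of $\nabla_{w_2}$ and $\Delta_{w_2}$ have weights in the root lattice. Let $\lambda$ be such a weight, closer than $e_{w_2}$. It is not in the chamber $w_1$, since there every weight other than $e_{w_1}$ has $N\ge61/2+3/2$. So its chamber is lower. By \eqref{reduce} and induction, $\cE_\lambda\in\cL_-$, as required.

We have obtained admissible subcategories
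\[
\cL_-\subset\sD\subset\sD(9)^\perp\subset\cL_+,
\]
whose Grothendieck groups have ranks $27,27,29,29$. Since $\cL_+/\cL_-$ is generated by a block, the two outer inclusions are equalities. This settles the case $a=8$.

For $a=2,4$, let $\cU$ be the tautological subbundle. Put $P=\wedge^2\cU^*$ on $\Gr(3,6)$. On $\mathbb S_{12}$ let $P$ be the nonsplit extension of $\wedge^2\cU^*$ by $\sO$. The twists of $(\sO,\cU^*,P)$ by $0,\ldots,r-1$ form an exceptional collection, whose orthogonal is generated by a block of two objects. This is proved in \cite{KS} for $a=2$ and in \cite{BFS} for $a=4$.

Replace the starting triple by $(P(-1),\sO,\cU^*)$, and mutate $P(-1)$ to the right through $\sO$. We get the quotient bundle $Q$ of $\CC^6\ts\sO$ by $P(-1)=\cU$ if $a=2$. If $a=4$ we get the quotient $Q$ of $V\ts\sO$ by the affine tangent bundle $P(-1)$, and $Q^*\cong P(-1)$. In both cases Bott's theorem shows that all factors of $Q^*\ts\cU^*$ are acyclic. So $\EE_0=\{\sO\}$ and $\EE_1=\{Q,\cU^*\}$ have the required property.
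\end{proof}

\section{Mutations on the universal hyperplane section}\label{s3}

From now on $X$ is any of the three varieties. Put $\cB=\langle\EE_0,\EE_1\rangle$ and $\cR=\langle\cB(1),\ldots,\cB(r)\rangle^\perp$. Then
\begin{equation}\label{sod}
\Db(X)=\langle\cB,\cR,\cB(1),\ldots,\cB(r-1)\rangle.
\end{equation}
Let $\tau$ be the twist by $\sO(1)$ followed by the left mutation through $\cB(1)$. It is an autoequivalence of $\cR$, and $\tau^r[-d]$ is the inverse Serre functor \cite[\S2]{KS}. It permutes the two generators of $\cR$ up to shifts, while the Serre functor fixes them. Since $d/r=3/2$, it must exchange them. So we can choose generators $R_1,R_2$ with
\[
\tau R_1=R_2,\qquad\tau R_2=R_1[3].
\]
The left mutation of $R_1$ through $\cB$ is $R_2(-1)$. Hence \eqref{sod} gives part (1) of the theorem, with $\cA=\langle R_2(-1),\cB\rangle$.

We work with enhanced $\PP$-linear categories as in \cite{Per}. All subcategories of $\Db(\cH)$ are thick and $\PP$-linear. We write $F(k)$ and $F\{k\}$ for twists by $\sO_X(k)$ and $\sO_\PP(k)$, and omit pullbacks from $X$. The relative complex of morphisms is denoted $\cHom(F,F')\in\Db(\PP)$. Relative duality reads
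\[
\cHom(F,F')^\vee\cong\cHom(F'(r-1)\{-1\}[1-d],F).
\]
A complex is said to be $\le m$ if it has no cohomology in degrees above $m$. For $E,E'\in\Db(X)$, the equation of $\cH$ gives a triangle
\begin{equation}\label{koszul}
\RHom(E(1),E')\ts\sO_\PP(-1)\to\RHom(E,E')\ts\sO_\PP\to\cHom(E,E').
\end{equation}

By \eqref{koszul}, any $2r-2$ consecutive blocks form a relative exceptional collection on $\cH$, and each is still a block. Put
\[
\cC_j=\langle\EE_{j+1},\ldots,\EE_{j+2r-2}\rangle^\perp\subset\Db(\cH).
\]
By duality $\EE_{j+2r-2}^\perp={}^\perp\EE_j$. So the left mutation $L_j$ through $\EE_j$ is an equivalence $\cC_j\to\cC_{j-1}$. By \eqref{koszul} again, $R_1$ and $R_2$ lie in $\cC_1$, and
\[
\cC=\cC_1\cap R_2^\perp.
\]
Let $\Se$ be the relative Serre functor of $\cC_1$. Define an autoequivalence of $\cC_1$ by
\[
\Sigma F=L_2L_3(F(1))\{1\}[-2].
\]

\begin{lem}\label{sigma}
The functor $\Sigma$ has the following properties.
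\begin{enumerate}
\item $\Se^{-1}\cong\Sigma^{r-1}\{-r\}[a]$.
\item $\Sigma R_1=R_2\{1\}[-2]$ and $\Sigma R_2=R_1\{1\}[1]$.
\item For $F\in\cC_1$ there is a morphism $\Sigma F\to F$ whose cone lies in the subcategory generated by $R_1,R_2$. It is an isomorphism if $\cHom(R_1\oplus R_2,F)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathrm{pr}$ be the left adjoint of $\cC_1\subset\Db(\cH)$. It kills $\cB(1),\ldots,\cB(r-1)$. For $F\in\cC_1$ and $k\le r-1$ we have $\mathrm{pr}(F(k))=\Sigma^kF\{-k\}[2k]$. Since $\Se^{-1}F=\mathrm{pr}(F(r-1))\{-1\}[1-d]$ and $2r-d-1=a$, we get (1). We also have $\mathrm{pr}(R_i(1))=\tau R_i$, which gives (2).

Let $\iota$ be the embedding of the divisor $\cH$ in $X\times\PP$. Apply $\mathrm{pr}$ to the triangle
\[
\iota^*\iota_*F(1)\to F(1)\to F\{-1\}[2].
\]
This gives a morphism $\Sigma F\to F$, whose cone is $\mathrm{pr}(\iota^*\iota_*F(1))$ up to twist and shift. By \eqref{sod}, $\iota_*F$ lies in $\langle\cB,\cR\rangle\boxtimes\Db(\PP)$. It lies in $\cB\boxtimes\Db(\PP)$ if $\cHom(R_1\oplus R_2,F)=0$. This proves (3).
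\end{proof}

Let $q:\cC_1\to\cC$ be the left mutation through $R_2$, and put $T=qR_1$. The inverse relative Serre functor of $\cC$ is $q\Se^{-1}$.

\begin{lem}\label{cover}
The complex $\cHom(T,T)$ is the sheaf of algebras $\sO_\PP\oplus\sO_\PP(-2)$ of a double cover $Y'\to\PP$, given by an equation $t^2=f$ with $f$ a quartic form or zero. Moreover $q\Se^{-1}T\cong T\{-2\}$.
\end{lem}

\begin{proof}
We have $\RHom(R_i(1),R_j)=\RHom(\tau R_i,R_j)$. So \eqref{koszul} gives $\cHom(R_i,R_i)=\sO_\PP$, and
\[
\cHom(R_1,R_2)=\sO_\PP(-1)[1],\qquad\cHom(R_2,R_1)=\sO_\PP(-1)[-2].
\]
Thus $T$ is defined by a triangle $R_2\{-1\}[-2]\to R_1\to T$. Applying $\cHom(R_1,-)$, we see that $\cHom(T,T)=\cHom(R_1,T)$ is an extension of $\sO_\PP(-2)$ by the unit $\sO_\PP$. The trace splits it, which gives the first claim.

By Lemma \ref{sigma}, $\Sigma^2R_i=R_i\{2\}[-1]$. Since $r-1=2a+1$, we get $\Se^{-1}R_i=\Sigma R_i\{-2\}$. So $q\Se^{-1}R_1=0$ and $q\Se^{-1}R_2=T\{-1\}[1]$. The second claim follows from the same triangle.
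\end{proof}

By Morita theory, the subcategory $\cN\subset\cC$ generated by $T$ is the category of perfect complexes on $Y'$. Write $\Phi$ for its embedding, and $\Psi=\cHom(T,-):\cC\to\Db(Y')$. For $F,F'\in\cC$, define $\bHom(F,F')$ by the triangle
\begin{equation}\label{quot}
\Psi F'\ts^{\mathbf L}_{Y'}\cHom(F,T)\to\cHom(F,F')\to\bHom(F,F').
\end{equation}
It vanishes if either argument lies in $\cN$. So it only depends on the images of $F,F'$ in $\cC/\cN$.

The next lemma is where we use that there are two blocks and that they consist of sheaves.

\begin{lem}\label{bound}
There is an object $Q\in\cC$ such that $T\oplus Q$ generates $\cC$ and $\bHom(Q,Q)\le0$.
\end{lem}

\begin{proof}
Let $E_j$ be the sum of the bundles in $\EE_j$. Let $\Pi_j=L_{j+1}\cdots L_{j+2r-2}E_j$ be its projection to $\cC_j$. Carry $\Pi_j$ to $\cC_1$ by the equivalences $L_k$ or their inverses, shift it by $[-j]$, and call the result $Q_j$. Then $\Sigma Q_j=Q_{j+2}\{1\}$.

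The category $\Db(\cH)$ is generated by pullbacks from $X$. So by \eqref{sod}, $\cC_1$ is generated by $Q_0,Q_1,R_1,R_2$. We take $Q=q(Q_0\oplus Q_1)$.

Say that $F\in\Db(\cH)$ has \emph{level} $m$ if its derived restriction to every hyperplane section has no cohomology in degrees below $m$. If so, the derived fibres of $\cHom(E_k,F)$ lie in degrees at least $m$, because $E_k$ is a vector bundle. Hence $L_kF$ has level $m-1$.

By duality, $\cHom(E_{j+2r-2},E_j)$ is a vector bundle placed in degree $d-1$. So the cone of $E_j\to L_{j+2r-2}E_j$ has level $d-2$. The remaining $2r-3$ mutations fix $E_j$, and lower the level of this cone to $d+1-2r=-a$. Thus $\Pi_j$ has level $-a$. For $j\ge i$ we have
\[
\cHom(Q_i,Q_j)=\cHom(E_i,L_{i+1}\cdots L_j\Pi_j)[i-j].
\]
So the derived fibres of this complex lie in degrees at least $-a$, and its dual is $\le a$. By Lemma \ref{sigma}(1), the dual is $\cHom(Q_{j+2r-2},Q_i)[-a]$, up to a twist. We conclude that
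\begin{equation}\label{neg}
\cHom(Q_j,Q_i)\le0\qquad\text{for } j\ge i+2r-2.
\end{equation}

Up to a twist, $\cHom(Q_{j+4},R_k)=\cHom(Q_j,R_k)[1]$ by Lemma \ref{sigma}(2). Hence $\cHom(Q_j,R_2)$ and $\cHom(qQ_j,T)=\cHom(Q_j,T)$ move to arbitrarily negative degrees as $j\to\infty$. Fix $i$ and take $j\gg0$. Then \eqref{neg} and the mutation triangle for $qQ_i$ give $\cHom(qQ_j,qQ_i)\le0$. By \eqref{quot}, $\bHom(qQ_j,qQ_i)\le0$. Finally, by Lemma \ref{sigma}(3), the image of $qQ_j$ in $\cC/\cN$ only depends, up to a twist, on the parity of $j$.
\end{proof}

\section{Proof of the main result}\label{s4}

Part (1) was proved at the start of Section \ref{s3}. For part (2), we modify $Q$ by an object of $\cN$, and show that together with $T$ it becomes a tilting object over $\PP$.

We use the following remark, over $\PP$ and over its local rings. Suppose a quasi-coherent complex $K$ on $\cH$ has $\cHom(F,K)$ bounded and coherent for all perfect $F$. Then $K$ is bounded and coherent, by Beilinson's resolution on $\PP(V)$. So it is perfect, as $\cH$ is smooth. In particular, let $\Gamma$ be the dg algebra of endomorphisms of a generator of $\cC$. Then every $\Gamma$-module with bounded coherent cohomology comes from an object of $\cC$.

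\medskip
We first choose the generator. Resolve $\Psi Q$ by sums of line bundles on $Y'$ and truncate far to the left. This gives a perfect complex $P$ and a morphism $P\to\Psi Q$ with cone $M[n]$, where $M$ is a maximal Cohen--Macaulay sheaf. Equivalently, $M$ is locally free over $\sO_\PP$. Let $\Theta[n]$ be the cone of the adjoint morphism $\Phi P\to Q$. Then $T\oplus\Theta$ generates $\cC$, and
\[
\Psi\Theta=M,\qquad\bHom(\Theta,\Theta)\le0.
\]
By Lemma \ref{cover} and duality, $\cHom(\Theta,T)$ is a twist of the $\sO_\PP$-dual of $M$. So it is also a vector bundle in degree zero.

Put $\Gamma=\cHom(T\oplus\Theta,T\oplus\Theta)$. By \eqref{quot}, $\cHom(\Theta,\Theta)\le0$, so $\Gamma\le0$. Its dual can be bounded in the same way. Let $\Theta'=q\Se^{-1}\Theta$. Then
\[
\cHom(\Theta,\Theta)^\vee=\cHom(\Theta',\Theta),\qquad\cHom(\Theta',T)=M^\vee.
\]
By Lemma \ref{sigma}, $\Theta'\cong\Theta\{-r\}[a]$ in $\cC/\cN$. Hence $\bHom(\Theta',\Theta)\le a$, and \eqref{quot} gives $\Gamma^\vee\le a$. Thus $\Gamma$ is locally a complex of free $\sO_\PP$-modules placed in degrees $-a,\ldots,0$.

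\medskip
Next we compare $\cC$ with $\cN$ in small codimension. Let $e\in H^0(\Gamma)$ be the projector onto $T$, and let $Z\subset\PP$ be the support of $H^0(\Gamma)/(e)$. We claim that $\operatorname{codim}Z\ge a$.

Let $\eta\in Z$ have codimension $c$, and work over the local ring $A=\sO_{\PP,\eta}$. Choose a simple module over $H^0(\Gamma)_\eta/(e)$. Since $\Gamma\le0$, it is a $\Gamma_\eta$-module with no negative self-extensions. By the remark above, it comes from an object $K$ of the localization of $\cC$. The complex $B=\RHom(K,K)$ has finite length cohomology, lies in degrees at least $0$, and has $H^0(B)\ne0$.

As $e$ kills our module, $\cHom(T,K)=0$. So $\cHom(R_1\oplus R_2,K)=0$. Lemma \ref{sigma} gives $\Sigma K\cong K$ and $\Se^{-1}K\cong K[a]$. Therefore
\[
\RHom_A(B,A)\cong B[-a].
\]
The left side is $\le c$, because $A$ is regular of dimension $c$. The right side has nonzero cohomology in degree $a$. So $c\ge a$, as claimed.

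Outside $Z$, the identity of $\Theta$ locally factors through a sum of copies of $T$. So there $\cC=\cN$, and $\Gamma$ is a vector bundle in degree zero. Conversely, at a point where $\cC=\cN$, the sheaf $M$ is perfect on $Y'$, hence locally free, and the point is not in $Z$. Thus $Z$ is the locus where $\cC\ne\cN$.

\medskip
We can now conclude. The complex $\Gamma$ has length at most $a$, and its cohomology in negative degrees is supported in codimension at least $a$. By the acyclicity lemma of Peskine and Szpiro \cite{PS}, this cohomology vanishes. So $\Gamma$ is a coherent sheaf of algebras $\Lambda$, of projective dimension at most $a$ over $\sO_\PP$. The functor $\cHom(T\oplus\Theta,-)$ is a $\PP$-linear equivalence from $\cC$ to the category of perfect $\Lambda$-modules. By the remark above, every coherent $\Lambda$-module is perfect. So $\cC\simeq\Db(\Lambda)$, and $\Lambda$ has finite homological dimension.

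Outside $Z$, the same remark shows that every coherent sheaf on $Y'$ is perfect. So $Y'$ is regular there, and $f\ne0$. The connected group $G$ preserves the isomorphism classes of $R_1$ and $R_2$, hence that of $T$. Therefore it preserves both the quartic $\{f=0\}$ and the closed set $Z$. It follows that $\{f=0\}=X^\vee$, that is, $Y'=Y$. Since $\operatorname{codim}Z\ge2$, it also follows that $Z$ lies in the singular locus of $X^\vee$, which has codimension $a+3$.

Thus $\Lambda$ has projective dimension at most $a$ and is locally free outside codimension $a+3$. So it is reflexive. The morphism $\Lambda\to\mathcal End_Y(\sO_Y\oplus M)$ induced by $\Psi$ is an isomorphism outside $Z$, and its target is reflexive too. Hence it is an isomorphism. This proves the theorem. \qed

\medskip
For $a=2,4$, our block $\cB$ differs from those of \cite{KS,BFS} by moving one bundle from the end of the collection to its beginning. The corresponding dual categories are related by the mutation through that bundle. So the theorem also holds for those Lefschetz decompositions.

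\begin{proof}[Proof of the corollary]
The space $\PP(W)$ misses $Z$, so the restriction of $(Y,\Lambda)$ to it is Morita equivalent to $Y_W$. We apply the main theorem of homological projective duality \cite[Theorem 6.3]{Kuz07}; see also \cite{Per}. It gives
\[
\Db(X_W)=\langle\mathcal K,\cB(1),\ldots,\cB(r-\ell)\rangle,
\]
where $\mathcal K$ is the left orthogonal in $\Db(Y_W)$ of the $\ell-2$ smallest components of the dual Lefschetz decomposition, twisted by $2-\ell,\ldots,-1$. Since $\ell\le r$, each of them is generated by the projection to $\cC$ of the second twist of $R_2(-1)$, the generator of $\cA\cap\cB^\perp$. This projection is $q\tau R_2=T[3]$, and $T$ corresponds to $\sO_Y$. Hence $\mathcal K=\mathcal K(Y_W)$.
\end{proof}

\end{document}
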